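\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The spectral gap of the periodic stochastic six vertex model and ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic six vertex model and the asymmetric simple exclusion process on a ring of $L$ sites. For every asymmetry and every density, we prove that the spectral gap is asymptotic to an explicit constant times $L^{-3/2}$, as predicted by Gwa and Spohn and by Kim. We also show that the whole low-lying spectrum converges, after rescaling, to an explicit set which does not depend on the asymmetry. The proof is an asymptotic analysis of the coupled Bethe equations that makes no hypothesis on the location of their roots.
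\end{abstract}

\maketitle

\section{Introduction}
Integrable models in the KPZ universality class are well understood on the line, in large part because they embed into measures on partitions such as the Macdonald process \cite{BC14}. On a ring the picture is far less complete. He and Wheeler \cite{HW23} embedded a quasi-periodic stochastic six vertex model into the periodic Hall--Littlewood process. For the exactly periodic model their matching retains only the stationary measure, and they ask how its behavior at finite times can be reached. The approach to stationarity is governed by the top of the spectrum of the transfer matrix.

Precise predictions for this part of the spectrum have existed for over thirty years. Dhar \cite{D87} and Gwa and Spohn \cite{GS92a,GS92b} used the Bethe ansatz to argue that the gap is of order $L^{-3/2}$, identifying the KPZ dynamical exponent. The constant was computed for the totally asymmetric exclusion process (TASEP) in \cite{GS92b,GM05}, and for the partially asymmetric one (ASEP) by Kim \cite{K95}. Prolhac \cite{P14} described the higher eigenvalues of TASEP as particle--hole excitations. These computations assume that the top eigenvalues come from small modifications of the ground state Bethe roots.

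Rigorous work with Bethe roots has been confined to determinantal models, where the equations decouple. For periodic TASEP the height fluctuations are known \cite{BL18,BLL26}, as is the order of the mixing time \cite{SS22}. For periodic ASEP there are exact formulas \cite{LSW20}, but they have resisted asymptotic analysis. Aggarwal, Corwin, and Schmid \cite{ACS26} recently obtained the scaling limit of its height function by a gluing argument which avoids the Bethe equations, and they single out the use of exact structure in this setting as an important problem. Convergence of the height function does not by itself control eigenvalues, and we know of no proof of the predicted gap for any partially asymmetric model on a ring.

In this paper, we prove these predictions by analyzing the coupled Bethe equations.

\subsection{The spectral gap}
Place $N$ particles on $\mathbb Z/L\mathbb Z$, at most one per site, and let $q\in[0,1)$. We set
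\[
\rho=N/L,\qquad \varsigma=\sqrt{\rho(1-\rho)},
\]
and assume throughout that $\rho$ stays in a compact subset of $(0,1)$. In \emph{ASEP}, particles jump to empty neighboring sites, at rate $1$ to the left and rate $q$ to the right. We write $\cL$ for its generator.

In the \emph{stochastic six vertex model}, particles are vertical arrows on a cylinder. Let $\beta=\frac{y-1}{y-q}$ with $y>1$. An arrow which enters a vertex alone goes straight with probability $\beta$ if it is vertical and $q\beta$ if it is horizontal, and otherwise it turns right or up, respectively. Two arrows pass through each other. These are the weights of \cite{HW23} with $t=q$ and $a_ib_j=1/y$, up to the choice of axes. Let $\mathbf A(y)$ be the transfer matrix of one closed row. Its rows sum to $1+q^{L-N}\beta^L$, and dividing by this number gives a Markov matrix $T_y$.

Let $\nu_*$ be the unique real solution of
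\[
2\re\sqrt{2\pi i-2\nu}=\frac1{2\pi}\int_{\mathbb R}\log\big(1+e^{\nu-p^2/2}\big)\,dp,
\]
and define
\[
\kappa=-\frac23\re\,(2\pi i-2\nu_*)^{3/2}-\frac1{2\pi}\int_{\mathbb R}p^2\log\big(1+e^{\nu_*-p^2/2}\big)\,dp .
\]
Numerically $\kappa/2=6.509\dots$, the constant of \cite{GS92b}. Our first main result is the following.

\begin{theorem}\label{thm:gap}
Fix $q\in[0,1)$ and $y>1$. As $L\to\infty$, the nonzero eigenvalues $E$ of $\cL$ and the eigenvalues $\Lambda\neq1$ of $T_y$ satisfy
\[
\min_E(-\re E)\sim(1-q)\,\kappa\varsigma L^{-3/2},\qquad
\min_\Lambda(1-|\Lambda|)\sim\frac{y(y-1)}{(\rho+(1-\rho)y)^3}\,\kappa\varsigma L^{-3/2}.
\]
\end{theorem}

\subsection{The low-lying spectrum}
For $|\im\nu|<\pi$ and $j\in\mathbb Z+\frac12$, let
\[
\lambda_j=\sqrt{4\pi ij-2\nu},\qquad G(p)=\log\big(1+e^{\nu-p^2/2}\big),\qquad I(\nu)=\frac1{2\pi}\int_{\mathbb R}G(p)\,dp,
\]
with principal branches, extended by continuity to $|\im\nu|=\pi$. Consider finite sets $P,H\subset\mathbb Z+\frac12$ with $|P|=|H|$, and $\nu$ such that
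\begin{equation}\label{eq:limit}
\sum_{j\in P\sqcup H}\lambda_j=I(\nu).
\end{equation}
Let $\Sigma$ be the set of all resulting pairs $(k,\mathsf e)$, where
\begin{equation}\label{eq:ke}
k=\sum_{j\in P}j-\sum_{j\in H}j,\qquad
\mathsf e=\frac13\sum_{j\in P\sqcup H}\lambda_j^3+\frac1{2\pi}\int_{\mathbb R}p^2G(p)\,dp.
\end{equation}
This is the set found for TASEP in \cite{P14}. An eigenvalue $E$ of $\cL$ has \emph{momentum} $k\in(-L/2,L/2]$ if it occurs on the subspace where translation acts by $e^{2\pi ik/L}$. We then define $\widehat E$ by
\[
E=(1-q)\Big(\frac{2\pi ik(2\rho-1)}{L}+\frac{\varsigma\widehat E}{L^{3/2}}\Big).
\]

\begin{theorem}\label{thm:spectrum}
Let $L\to\infty$, with $q=q_L$ in a compact subset of $[0,1)$.
\begin{enumerate}
\item If $E=E_L\neq0$ are eigenvalues with $\re\widehat E$ bounded below, then a subsequence of $(k,\widehat E)$ converges to a point of $\Sigma$.
\item Every point of $\Sigma$ is the limit of $(k,\widehat E)$ for some eigenvalues $E_L$.
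\end{enumerate}
\end{theorem}

The difficulty is that the Bethe equations have exponentially many solutions, and all but a few must be excluded. Our key step is probabilistic. A slowly decaying eigenvector is almost invariant under local permutations, and an $L^1$ estimate turns this into a bound on its transfer matrix eigenvalue at \emph{complex} $y$. The bound holds on a half-plane whose boundary passes exactly through the KPZ critical point. It forces the Bethe equations to take the TASEP form near that point, after which an inequality bounds the number of excitations by the energy.

\begin{remark}
We do not compute multiplicities, nor the finite time law of the winding asked about in \cite{HW23}. We also evolve row by row, whereas \cite{HW23} evolves by rectangular blocks.
\end{remark}

\subsection{Organization}
Section \ref{sec:prelim} collects background on transfer matrices and the Bethe equations. Section \ref{sec:limit} locates the top of $\Sigma$. Section \ref{sec:apriori} contains the probabilistic estimates. We prove Theorem \ref{thm:spectrum} in Section \ref{sec:bethe} and Theorem \ref{thm:gap} in Section \ref{sec:6v}.

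\subsection{Notation}
Norms $\|\cdot\|_p$ refer to the uniform measure $\pi$ on configurations $\eta$. We let $\sigma_x$ exchange sites $x$ and $x+1$, and set $\cE(f)=\sum_x\|f-f\circ\sigma_x\|_2^2$. Constants $c,C>0$ do not depend on $L$ and may change from line to line.

\section{Preliminaries}\label{sec:prelim}
\subsection{Transfer matrices}
By the Yang--Baxter equation, the matrices $\mathbf A(y)$, $y\in\mathbb C\setminus\{q\}$, commute. At $y=1$ we get the translation $S$. Write $\cL=\sum_x\cL_x$ as a sum of bond generators. Then $S^{-1}\mathbf A(y)$ is the cyclically ordered product of the gates $1+\beta\cL_x$, up to a term of order $\beta^L$. So $\cL$ belongs to the commuting family. A \emph{joint eigenvalue} is a rational function $\A(y)$ whose only pole is at $y=q$, and
\begin{equation}\label{eq:Avalues}
\A(1)=e^{2\pi ik/L},\qquad (1-q)\A'(1)/\A(1)=E,\qquad \A(\infty)=1+q^{L-N}.
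\end{equation}
We call the state of a horizontal edge, $0$ or $1$, the \emph{carrier}. Summing over the outgoing vertical edge, the carrier crosses an occupied or an empty site with the matrix
\begin{equation}\label{eq:carrier}
\begin{pmatrix}\beta&1-\beta\\0&1\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}1&0\\1-q\beta&q\beta\end{pmatrix}.
\end{equation}
The eigenvalues are $1,\beta$ and $1,q\beta$, respectively.

We use three standard facts.
\begin{enumerate}
\item[(F1)] Both $\cL$ and its transpose are Markov generators preserving $\pi$. A normalized left or right eigenvector $v$ has $-\re E=\frac{1+q}4\cE(v)$. The Poincar\'e constant of symmetric exclusion on an interval of length $\ell$ is at most $C\ell^2$. In particular $\re E\le-cL^{-2}$ if $E\ne0$.
\item[(F2)] The logarithmic Sobolev inequality $\operatorname{Ent}_\pi(f^2)\le CL^2\cE(f)$ holds \cite{LY98}. By \cite[Theorem 3.5]{DS96}, the semigroups of $\cL$ and of its transpose are therefore contractions from $L^2$ to $L^p$ at time $CL^2\log p$, for $p\geq2$.
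\item[(F3)] The conserved charges are local \cite{L76}. For fixed $j$ and large $L$, the Baker--Campbell--Hausdorff formula writes the coefficient of $\beta^j$ in $\log(S^{-1}\mathbf A)$ as a sum of products of $j$ bond generators. The coefficients are bounded, and each bond occurs in a bounded number of terms.
\end{enumerate}

\subsection{The Wronskian equation}
We use the Wronskian form of the Bethe equations \cite{PS99,P10}. Let $a$ and $b$ be polynomials with constant term $1$ and degrees at most $N$ and $L-N$. Write $a_j=a(q^j/y)$ and $b_j=b(q^jy)$, and let
\[
\psi=y^{-N}(1-y)^L,\qquad\phi=q^{L-N}\beta^L,\qquad\tilde\phi=q^N\Big(\frac{1-y}{1-qy}\Big)^L.
\]
For a \emph{twist} $\zeta$, consider the equation in $(a,b,z)$, with $z\in\mathbb C$,
\begin{equation}\label{eq:W}
a_0b_0-\zeta a_1b_1=z\psi,
\end{equation}
and associate to a solution the functions
\begin{equation}\label{eq:TQ}
\A=\frac{a_0+\zeta\phi a_2}{a_1},\qquad\B=\frac{b_0+\zeta\tilde\phi b_2}{b_1},\qquad Y=\A\B-\zeta.
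\end{equation}
Multiplying out gives
\begin{equation}\label{eq:Y}
Ya_1b_1=z\psi+\zeta\phi a_2b_0+\zeta\tilde\phi a_0b_2+\zeta^2\phi\tilde\phi a_2b_2.
\end{equation}

\begin{proposition}\label{prop:bethe}
Every joint eigenvalue $\A$ comes from a solution of \eqref{eq:W} with $\zeta=1$, for which $Y$ vanishes to order $L$ at $y=1$ and $\B(1/y)$ is a joint eigenvalue with $L-N$ particles and the same $E$. Conversely, if a solution with $\zeta=1$ is a limit of solutions with $|\zeta|<1$, then its $\A$ is a joint eigenvalue.
\end{proposition}

\begin{proof}
Deform $\mathbf A$ by using $\frac{y-x_j}{y-qx_j}$ in place of $\beta$ at site $j$, and by giving weight $\zeta$ to a horizontal arrow between sites $L$ and $1$. In $\psi,\phi,\tilde\phi$ replace $(1-y)^L$, $(y-q)^L$ and $(1-qy)^L$ by $\prod(x_j-y)$, $\prod(y-qx_j)$ and $\prod(x_j-qy)$.

Let $|\zeta|<1$, $|q|<1$ and $x_j\neq0$. Then \eqref{eq:W} forces $z\ne0$, and it is equivalent to
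\[
Q(y)R(y)-\zeta q^NQ(y/q)R(qy)=(1-\zeta q^{L-N})\prod_j(y-x_j)
\]
for monic polynomials $Q=y^Na(1/y)$ and $R\propto b$ of degrees $N$ and $L-N$. This system is weighted homogeneous. Since $\zeta q^n\neq1$ for $n\ge0$, comparing lowest order terms shows that $x=0$ admits only $Q=y^N$, $R=y^{L-N}$. So the solutions form a branched cover of the parameter space, and its degree is $\binom LN$, as one sees at $\zeta=0$. Symmetric functions of the solutions are therefore analytic in the parameters.

Evaluating \eqref{eq:W} at $y$ and $qy$, for a root $y$ of $Q$, gives the usual Bethe equations. For generic $q,x$ and small $\zeta$, the $\binom LN$ solutions thus give a basis of Bethe vectors with eigenvalues $\A$ \cite{TV95}. For such parameters $a_1b_1\neq0$ at each $x_j$, so $Y(x_j)=0$ by \eqref{eq:Y}. By analytic continuation, the joint spectrum equals the multiset of the $\A$ for all $|\zeta|<1$, and $Y$ vanishes to order $L$ at $1$ when all $x_j=1$. The substitution $y\mapsto1/y$ exchanges $(a,\A,N)$ with $(b,\B,L-N)$, so $\B(1/y)$ is also a joint eigenvalue.

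Now take $x_j=1$ and let $\zeta\to1$. Expanding \eqref{eq:TQ} at $y=\infty$ determines the coefficients of $a$ recursively from $\A$. At step $n$ one divides by $(1-q^n)(1-\zeta q^{L-N+n})$, which does not vanish at $\zeta=1$. So $a$ stays bounded, as does $b$ by symmetry, and then $z$. We may therefore pass to the limit. The two values of $E$ agree because $\A\B=1+O((y-1)^L)$.
\end{proof}

\section{The limiting spectrum}\label{sec:limit}
In this section we show that $-\kappa$ is the top of $\Sigma$. Write $\nu=\tau+i\theta$.

\begin{proposition}\label{prop:top}
Every solution of \eqref{eq:limit} has $P\ne\emptyset$ and $\tau>3$, and only finitely many have $\re\mathsf e\geq-K$, for any $K$. The maximum of $\re\mathsf e$ is $-\kappa<0$. It is attained exactly at $\nu=\nu_*$, $P=\{\pm\frac12\}$, $H=\{\mp\frac12\}$.
\end{proposition}

We first record some estimates. Since $\re\lambda_j^2=-2\tau$,
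\begin{equation}\label{eq:cube}
|\lambda_j|^2=2(\re\lambda_j)^2+2\tau,\qquad\re(\lambda_j^3+6\tau\lambda_j)=-2(\re\lambda_j)^3.
\end{equation}
Hence for a solution of \eqref{eq:limit},
\begin{equation}\label{eq:ree}
-\re\mathsf e=W(\nu)+\frac23\sum_{P\sqcup H}(\re\lambda_j)^3,\qquad W(\nu):=\frac1{2\pi}\int(2\tau-p^2)\re G(p)\,dp.
\end{equation}
For $\tau>0$, let $p_0=\sqrt{2\tau}$ and $u=\tau-p^2/2$. Then $|u|\ge\frac{p_0}2(p_0-|p|)$ for $|p|<p_0$, and $|u|\geq p_0(|p|-p_0)$ otherwise. So $\int h(|u|)\,dp\le\frac6{p_0}\int_0^\infty h$ for decreasing $h\ge0$. Also $|\re G-u^+|\le(e^{|u|}-1)^{-1}$, and $0\le G-u^+\le e^{-|u|}$ if $\theta=0$. It follows that
\begin{equation}\label{eq:IW}
0\le I(\tau)-\frac{p_0^3}{3\pi}\le\frac3{\pi p_0},\qquad\Big|W(\nu)-\frac{4p_0^5}{15\pi}\Big|\le\frac\pi{p_0}.
\end{equation}
For $\tau\le1$, $W$ is bounded.

\begin{proof}[Proof of Proposition \ref{prop:top}]
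By conjugation we may take $\theta\in[0,\pi]$. On this strip $0\le\im I\le\im\lambda_{1/2}$. Indeed, the second inequality holds at $\theta=0$ and is an equality at $\theta=\pi$, so it follows from the Phragm\'en--Lindel\"of principle.

Suppose that $P\sqcup H$ has no negative element. If it is empty then $I=0$. Otherwise $\im I\geq2\im\lambda_{1/2}$, which forces $\im\lambda_{1/2}=0$. In both cases $\im I=0$, and either $I=0$ with $\theta=0$, or $\theta=\pi$ and $\tau\le0$. The first is impossible since $I(\tau)>0$. In the second $\re I<0$, contradicting \eqref{eq:limit}. If all elements are negative, then $\im\sum\lambda_j<0$, again impossible. So both signs occur.

Let $r_\tau(t)=(\sqrt{\tau^2+t^2}-\tau)^{1/2}$, so that $\re\lambda_j=r_\tau(|2\pi j-\theta|)$. It decreases in $\tau$, and for $\tau>0$ it is concave in $t\geq0$, hence subadditive.

If $P\sqcup H=\{\frac12,-\frac12\}$ and $\theta>0$, then $\im\sum\lambda_j<0$. So $\theta=0$, and \eqref{eq:limit} reads $2r_\tau(\pi)=I(\tau)$. The left side decreases and the right side increases. By \eqref{eq:IW},
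\[
2r_3(\pi)>2.31>1.95>I(3),\qquad 2r_{15/4}(\pi)<2.14<2.17<I(15/4).
\]
So there is one root $\nu_*\in(3,15/4)$. By \eqref{eq:ree} and \eqref{eq:IW}, $0<\kappa<14.23+\frac43(1.16)^3<16.4$.

In every other case, either two elements of opposite sign differ by at least $2$, or $P=H=\{\pm\frac12\}$. If $\tau\le17/4$, subadditivity then gives
\[
\sum\re\lambda_j\ge r_{17/4}(4\pi)>3>2.96>I(17/4)\geq\re I(\nu),
\]
a contradiction. So $\tau>17/4$, and $-\re\mathsf e\geq W>16.7>\kappa$.

Finally, by \eqref{eq:ree} and \eqref{eq:IW}, a lower bound on $\re\mathsf e$ bounds $\tau$ and leaves finitely many choices of $P,H$. For each of them \eqref{eq:limit} is a nontrivial analytic equation, which continues across $|\theta|=\pi$ when $\tau>0$. So it has finitely many roots in a compact set.
\end{proof}

\section{A priori bounds for slow modes}\label{sec:apriori}
A \emph{slow mode} is a sequence of joint eigenvalues with $E\ne0$ and $\re E\ge-KL^{-3/2}$ for some fixed $K$, where $q$ stays in a compact subset of $[0,1)$. In this section we bound slow modes without using the Bethe ansatz. Let
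\[
m=\rho+q(1-\rho).
\]

\begin{proposition}\label{prop:apriori}
For a slow mode, uniformly for $\beta$ in a bounded subset of $\mathbb C$,
\[
|\A(y)|\le e^{CL^{19/20}}\max(1,m|\beta|)^L.
\]
Moreover, for each fixed $j\geq1$, the coefficient of $\beta^j$ in $\log(\A(y)/\A(1))$ is $O(L^{-1/4})$.
\end{proposition}

\begin{proof}
Let $v$ be a joint left eigenvector with $\|v\|_2=1$. By (F1), $\cE(v)\le CL^{-3/2}$. Since $\|\cL_x\bar v\|_2\le C\|v-v\circ\sigma_x\|_2$, (F3) bounds the coefficient of $\beta^j$ by $C\sum_x\|v-v\circ\sigma_x\|_2\le C\sqrt{L\cE(v)}$. This is the second claim.

For the first we use a block replacement, as in hydrodynamic limits \cite{GPV88}. By (F2) with $p=L$, and since every configuration has $\pi$-mass at least $2^{-L}$,
\[
\|v\|_\infty\le2\|v\|_L\le2e^{-CL^2\log L\,\re E}\le e^{CL^{1/2}\log L}.
\]
Cut the ring into blocks whose lengths $\ell_i$ are of order $L^{2/3}$. Let $1_{\mathbf n}$ be the indicator that block $i$ contains $n_i$ particles for all $i$. Call $\mathbf n$ \emph{typical} if $|n_i/\ell_i-\rho|\le L^{-1/20}$ for all $i$. Let $u$ be the orthogonal projection of $v$ onto the span of the typical $1_{\mathbf n}$.

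Symmetrizing $v$ in every block changes it by at most $CL^{4/3}\cE(v)=o(1)$ in squared norm, by (F1). The atypical $\mathbf n$ have total probability at most $e^{-cL^{17/30}}$, which is $o(\|v\|_\infty^{-2})$. Thus $\|v-u\|_2\to0$. Pairing the eigenvalue equation with $\bar u$ gives
\begin{equation}\label{eq:pair}
|\A|\,\|u\|_2^2\le\|v\|_\infty\|\mathbf A\bar u\|_1\le\|v\|_\infty\max_{\mathbf n\text{ typical}}\frac{\|\mathbf A1_{\mathbf n}\|_1}{\|1_{\mathbf n}\|_1},
\end{equation}
where we used $\|u\|_1\le1$.

Let $\mathsf K_i(\eta)$ be the product of the matrices \eqref{eq:carrier} along block $i$. Since arrows are conserved,
\[
\mathbf A1_{\mathbf n}(\eta)=\sum_{(c_i)}\prod_i\mathsf K_i(\eta)_{c_i,c_{i+1}}\,\mathbf 1\{n_i(\eta)+c_i-c_{i+1}=n_i\},
\]
where the $c_i\in\{0,1\}$ are the carriers between blocks. Each matrix \eqref{eq:carrier} acts on the weight of the occupied state as an affine map of slope $\beta$ or $q\beta$. So the entries of $\mathsf K_i$ are at most
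\[
C\sum_{r=0}^{\ell_i}|\beta|^r\,q^{\#\{\text{empty sites among the last }r\text{ of the block}\}}.
\]
Average this over the configurations of the block with $n'$ particles, where $|n'-n_i|\le1$. By Maclaurin's inequality, the mean of the power of $q$ is at most $(\rho'+q(1-\rho'))^r$, with $\rho'=n'/\ell_i$. This is at most $m^re^{C\ell_iL^{-1/20}}$. Also $\binom{\ell_i}{n'}\le C\binom{\ell_i}{n_i}$. Multiplying over the $O(L^{1/3})$ blocks, the ratio in \eqref{eq:pair} is at most $L^{CL^{1/3}}e^{CL^{19/20}}\max(1,m|\beta|)^L$.
\end{proof}

\section{Asymptotics of the Bethe equations}\label{sec:bethe}
In this section we prove Theorem \ref{thm:spectrum}. Fix a slow mode, and let $(a,b,z)$ be the solution with $\zeta=1$ from Proposition \ref{prop:bethe}. We pass to subsequences freely, and in particular assume that $q$ and $\rho$ converge. Compact subsets of a region always refer to the limiting region.

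We work in the coordinate
\[
s=\frac1{1-y}-(1-\rho),
\]
in which $y=1,\infty,0$ become $s=\infty,-(1-\rho),\rho$. Let $\Gamma$ be the imaginary axis together with $s=\infty$. In the $y$-plane it is a circle, and $\re s<0$ is its exterior. Define
\[
h_-=\log\Big(1+\frac s{1-\rho}\Big),\qquad h_+=\log\Big(1-\frac s\rho\Big),\qquad\Psi=-(1-\rho)h_--\rho h_+=\frac{s^2}{2\varsigma^2}+O(s^3).
\]
Then $z\psi=e^{\nu_0+L\Psi}$ for a constant $\nu_0$, where $\re\nu_0=-\infty$ if $z=0$. We have $\re\Psi<0$ on $\Gamma\setminus\{0\}$, and direct computation gives
\begin{equation}\label{eq:geom}
\frac{\partial\re\Psi}{\partial\log|y|}=-\re s,\qquad m\beta=\Big(1-\frac{(1-q)s}m\Big)^{-1}.
\end{equation}
So $m|\beta|\le1$ for $\re s\le0$, with equality only at the critical point $s=0$ of $\Psi$. Let
\[
\Omega_\pm=\{\pm\re s>0,\ \re\Psi>0\}.
\]
By \eqref{eq:geom}, $\Omega_-$ is a simply connected neighborhood of $y=\infty$ which is stable under $y\mapsto y/q$.

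The symmetry $y\mapsto1/y$, $\rho\mapsto1-\rho$ sends $s$ to $-s$ and exchanges $(a,\A)$ with $(b,\B)$. By Proposition \ref{prop:bethe} it preserves slow modes. So each statement below about $a$, $\A$, $\Omega_-$ has a mirror image about $b$, $\B$, $\Omega_+$, which we use without comment.

\subsection{Wiener--Hopf factorization}
We encode the eigenvalue by a contour integral and finitely many zeros, in the spirit of \cite{KB90}. Take an upward contour close to $\Gamma$ along which $1+Y=\A\B$ has a continuous logarithm vanishing at $s=\infty$. Let $\xi^-$ run over the zeros of $\A$ to its left, and $\xi^+$ over the zeros of $\B$ to its right. We call these the \emph{excitations}. By the argument principle there are equally many of each kind. Define
\[
\br f=\sum f(\xi^-)-\sum f(\xi^+)+\frac1{2\pi i}\int f'(s)\log(1+Y)\,ds,
\]
so that $\br1=0$. Comparing jumps, zeros and poles, Liouville's theorem gives
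\begin{equation}\label{eq:WH}
\exp\br{\log(1-\cdot/s_0)}=\begin{cases}e^{-2\pi ik/L}\A(s_0)&\text{for $s_0$ on the left},\\ e^{-2\pi ik/L}/\B(s_0)&\text{for $s_0$ on the right}.\end{cases}
\end{equation}
Expand this at $s_0=\infty$, evaluate it at $s_0=-(1-\rho)$ and $s_0=\rho$, and use \eqref{eq:Avalues} and Proposition \ref{prop:apriori}. We obtain
\begin{equation}\label{eq:known}
\br s=\frac E{1-q},\qquad\br{h_\pm}\equiv-\frac{2\pi ik}L+O(e^{-cL})\pmod{2\pi i},\qquad\br{s^j}=O(L^{-1/4})
\end{equation}
for each fixed $j\geq1$.

\subsection{The structure near the critical point}
\begin{lemma}\label{lem:structure}
A slow mode has the following properties.
\begin{enumerate}
\item $|Y|\le e^{-cL}$ in a neighborhood of any compact subset of $\Gamma\setminus\{0\}$.
\item $\A$ has $o(L)$ zeros in any compact subset of $\{\re s<0\}$.
\item On compact subsets of $\Omega_-$, the functions $a_0$ and $\A$ have no zeros, $\log a_0=o(L)$, and $\log\A=\log(a_0/a_1)+O(e^{-cL})$.
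\item $\re\nu_0=o(L)$, and in a fixed disc around $s=0$ we have $Y=e^{\nu_0+L\Psi-\Delta}$, where $\Delta$ is analytic and $\Delta=\log a_1+\log b_1+O(e^{-cL})=o(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sequence of analytic functions $f=f_L$, let
\[
f^*(y)=\lim_{r\to0}\limsup_{L\to\infty}\sup_{|y'-y|<r}L^{-1}\log|f(y')|.
\]
If $f^*<0$ on a compact set, then $f$ is exponentially small in a neighborhood of it. We use two facts about subharmonic functions. First, if $f^*\le0$ on a domain and $|f|\geq1$ at a fixed point of it, then $L^{-1}\log|f|\to0$ in $L^1_{\rm loc}$. Second, for such an $f$ the sub-mean inequality gives $g^*\le(fg)^*$ for every $g$. We refer to the latter as \emph{dividing by $f$}.

\emph{Step 1: bounding $a$.} Let $\mathcal D=\{m|\beta|<1\}$. In the $y$-plane this is the complement of a closed disc with $0$ in its interior, so $y/q\in\mathcal D$ for all $y$ near $\overline{\mathcal D}$. Proposition \ref{prop:apriori} gives $\A^*\le0$ on $\overline{\mathcal D}$. As $\A(\infty)\geq1$, the first fact gives (2). The strict inequality $q^{1-\rho}<m$ between means gives $\phi^*\le-c$ on $\overline{\mathcal D}$.

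For $|y|\ge L$, the absolute values of the weights at each vertex sum to at most $1+C/L$, so $|\A|\le C$. By the Schwarz lemma, $|\A-1-\phi|\le CL/|y|$ there. The ratio $r=a_0/a_1$ satisfies
\[
r(y)-1=(\A-1-\phi)+\phi\,\big(1-1/r(y/q)\big),\qquad r(\infty)=1.
\]
Iterating inward from infinity gives $|r-1|\le CL/|y|$ for $|y|\geq L^2$. So $a_0=\prod_{n\ge0}r(y/q^n)$ is bounded there. Any point near $\overline{\mathcal D}$ is reached in $O(\log L)$ further steps of the recursion $a_0=\A a_1-\phi a_2$, and every step but the last costs a factor of at most $e^{CL^{19/20}}$. Hence $a_0^*\le0$ on $\overline{\mathcal D}$, and $a_1^*,a_2^*\le0$ on a neighborhood of $\overline{\mathcal D}$. Since $a_0=a_1=1$ at $y=\infty$, we may divide by $a_0$ in $\mathcal D$, and by $a_1b_1$ near $\Gamma$.

\emph{Step 2: the size of $z$.} By Step 1 and \eqref{eq:Y},
\begin{equation}\label{eq:Yapprox}
Ya_1b_1=z\psi+O(e^{-cL})\qquad\text{in a fixed neighborhood of }\Gamma.
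\end{equation}
Let $\chi=\lim L^{-1}\re\nu_0$. Evaluating \eqref{eq:W} at $s=0$ gives $\chi\le0$. Dividing in \eqref{eq:Yapprox} gives $Y^*\le\max(\chi+\re\Psi,-c)$ on $\Gamma$, which proves (1). Since $Y$ vanishes to order $L$ at $s=\infty$, the Schwarz lemma also shows that the parts of the contour away from $0$ contribute $O(e^{-cL})$ to every $\br f$ that we consider.

Suppose $\chi<0$. Then $Y$ is exponentially small in a neighborhood of all of $\Gamma$. So the excitations stay away from $\Gamma$, and
\[
\frac{\re E}{1-q}=-\sum|\re\xi^\pm|+O(e^{-cL}).
\]
As $\re E\to0$, there are no excitations, and then $\re E=O(e^{-cL})$. This contradicts (F1). Hence $\chi=0$.

\emph{Step 3: the zero-free region.} We have $b_0^*\le0$ for $\re s\geq0$. For $\re s<0$, dividing \eqref{eq:W} by $a_0$ gives $b_0^*(y)\le\max(\re\Psi(y),b_0^*(qy))$. By \eqref{eq:geom}, $\re\Psi$ increases strictly along rays in this region. By induction on the number of steps needed for $q^ny$ to leave it, $b_0^*\le(\re\Psi)^+$ there. Consequently $b_0^*(qy)<\re\Psi(y)$ for finite $y\in\Omega_-$.

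Thus $a_1b_1/(z\psi)$ is exponentially small on compact subsets of $\Omega_-\setminus\{y=\infty\}$. It is analytic at $y=\infty$, so the same holds near that point. By \eqref{eq:W}, $a_0$ has no zeros on compact subsets of $\Omega_-$. The Borel--Carath\'eodory inequality gives $\log a_0=o(L)$, and then \eqref{eq:TQ} gives the rest of (3).

Finally, for $s$ near $0$ the points $y/q$ and $qy$ lie in compact subsets of $\Omega_-$ and $\Omega_+$. So (4) follows from (3) and \eqref{eq:Yapprox}, in a disc small enough that $z\psi$ dominates the error.
\end{proof}

By (4), the exponent $\nu_0+L\Psi-\Delta$ has a single critical point $s_c$ in a small fixed disc, and $|s_c|\le CL^{-1}\sup|\Delta|=o(1)$. So there is a conformal coordinate $\lambda/\sqrt L$ on this disc, converging as $L\to\infty$, such that
\begin{equation}\label{eq:morse}
Y=e^{\nu+\lambda^2/2},\qquad s-s_c=(\varsigma+o(1))\frac\lambda{\sqrt L}+O\Big(\frac{|\lambda|^2}L\Big).
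\end{equation}
Here $\nu=\tau+i\theta$ with $\tau=o(L)$ and $|\theta|\le\pi$. The local zeros of $1+Y$ are the points $\pm\lambda_j$. We let our contour follow $\lambda\in i\mathbb R$ near $0$ and rejoin $\Gamma$ where $Y$ is exponentially small. On it, $\log(1+Y)=G(p)$ at $\lambda=ip$.

If $|\theta|=\pi$, zeros may lie on this contour. In that case we compute \eqref{eq:WH} on a nearby contour and move it back. The resulting identity concerns only the function $1+e^{\nu+\lambda^2/2}$ with labelled zeros, and it is continuous in $\nu$. So all formulas remain valid with the boundary values of $\lambda_j$ and $G$.

\subsection{A test function}
Let $\mathcal F_\pm$ be the set of limit points of the excitations $\xi^\pm$. By Lemma \ref{lem:structure}, $\mathcal F_-$ is a compact subset of $\{\re s<0,\ \re\Psi\le0\}\cup\{0\}$. Near $0$ it lies on the two arcs of $\{\re\Psi=0\}$ tangent to the rays $\arg s=\pm3\pi/4$.

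\begin{lemma}\label{lem:test}
There is a function $f=c_-h_-+c_+h_++(\text{polynomial})$, with real $c_\pm$, bounded degree and bounded coefficients, such that $f=-s^3+O(s^4)$ at $0$, and $\pm\re f\geq c|s|^3$ on $\mathcal F_\pm$ for large $L$.
\end{lemma}

\begin{proof}
For $\sigma>0$ let
\[
f_\sigma(s)=3\sigma^2s-\tfrac32\sigma^3\log\frac{\sigma+s}{\sigma-s}=-s^3+O(s^5).
\]
Take $\sigma=1-\rho$ and $s=\sigma(-x+ip)$ with $x>0$. Then $\re f_\sigma\geq0$ if and only if $1+x^2+p^2\le2x\coth2x$. In that case $p^2\le x^2/3$. Since $|1+w|\le e^{\re w}$ when $\re w\geq|\im w|$, this gives $\rho\re h_+\le\sigma x$. Also
\[
|1+s/\sigma|^2\le2x(\coth2x-1)=e^{-2x}\frac{2x}{\sinh2x}<e^{-2x},
\]
so $\re h_-<-x$, and therefore $\re\Psi>0$. It follows that $\re f_{1-\rho}<0$ on $\mathcal F_-\setminus\{0\}$. By the description of $\mathcal F_-$ near $0$, in fact $\re f_{1-\rho}\le-c|s|^3$ there. Symmetrically, $\re f_\rho\geq c|s|^3$ on $\mathcal F_+$.

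Let $c_-=-\frac32(1-\rho)^3$ and $c_+=\frac32\rho^3$. Let $f_0$ be $c_-h_-+c_+h_+$ plus the cubic polynomial which makes $f_0=-s^3+O(s^4)$. Choose two closed discs tangent to $\Gamma$ at $0$, one containing $\mathcal F_-$ and the other $\mathcal F_+$. Consider the function equal to $(f_{1-\rho}-f_0)/s^3$ on the left disc and to $(f_\rho-f_0)/s^3$ on the right disc, at the limiting density. The logarithmic singularities cancel, so it is analytic inside the discs and continuous on their union, with value $0$ at $0$. By Mergelyan's theorem it is uniformly approximable by polynomials $p$ with $p(0)=0$. For a close enough $p$, take $f=f_0+s^3p$.
\end{proof}

\subsection{Counting the excitations}
We also use the function
\[
g=s-(1-\rho)^2h_-+\rho^2h_+=-\frac{s^3}{3\varsigma^2}+O(s^4).
\]
With $f$ as in Lemma \ref{lem:test}, \eqref{eq:known} gives
\begin{equation}\label{eq:fg}
\re\br f=O(L^{-1/4}),\qquad\re\br g=O(L^{-3/2}).
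\end{equation}

\begin{proposition}\label{prop:count}
For a slow mode, $\tau$ is bounded above. There are boundedly many excitations, each with $\lambda=O(1)$, and $s_c=O(L^{-3/2})$.
\end{proposition}

\begin{proof}
Fix a small $r>0$, depending on $f$. Let $F$ be the number of excitations with $|s|>r$. The others are at $-\lambda_j$ for $j\in P$ and at $\lambda_j$ for $j\in H$, for some sets $P,H$. Put
\[
R^5=1+(\tau^+)^{5/2}+\sum_{P\sqcup H}(\re\lambda_j)^3,\qquad M_n=\sum_{P\sqcup H}|\lambda_j|^n+\int|p|^{n-1}|G(p)|\,dp.
\]
At most $C(1+t^2)$ indices $j$ have $|\lambda_j|\le t$. By \eqref{eq:cube}, $|\lambda_j|\le2\max(R,\re\lambda_j)$. Splitting the sum according to whether $\re\lambda_j\le R$, we get
\begin{equation}\label{eq:M}
M_n\le CR^{n+2}\quad(n=1,2,3),\qquad|\tau|M_1\le CR^5.
\end{equation}
For the last bound when $\tau<0$, use $|\lambda_j|^2\geq2|\tau|$ and the decay of $G$. The same count and Lemma \ref{lem:structure}(2) show that there are $o(L)$ excitations in all. Thus $F=o(L)$ and $\delta:=R/\sqrt L=o(1)$.

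We next bound $s_c$. By \eqref{eq:WH} and $\br1=0$,
\[
\partial_s\log\A(s_0)=\Big\langle\frac1{s_0-\cdot}-\frac1{s_0-s_c}\Big\rangle=O(M_1L^{-1/2}+F+e^{-cL})
\]
on compact subsets of $\Omega_-$. By Lemma \ref{lem:structure}(3) and the Schwarz lemma at $y=\infty$, the same bound, multiplied by $1/|y|$, holds for $\log(a_0/a_1)$. Summing over the points $y/q^n$, $n\geq1$, bounds $\log a_1$ near $s=0$, and so bounds $\Delta$. Hence
\begin{equation}\label{eq:sc}
|s_c|\le C(\delta^3+F/L).
\end{equation}

Let $\varphi$ be either $f$ or $3\varsigma^2g$, and let $\tilde\varphi=\varphi-6\varsigma^2\tau L^{-1}s$. By \eqref{eq:known}, $\re\br{\tilde\varphi}=\re\br\varphi+o(L^{-3/2})$. For $|s|\le r$, Taylor expansion at $s_c$ and \eqref{eq:morse} give
\[
\tilde\varphi(s)-\tilde\varphi(s_c)=-\varsigma^3L^{-3/2}(\lambda^3+6\tau\lambda)+\mathrm{err},
\]
where
\[
|\mathrm{err}|\le(Cr+o(1))\frac{|\lambda|^3+|\tau||\lambda|}{L^{3/2}}+C\frac{|s_c||\lambda|^2}L+C\frac{|s_c|^2|\lambda|}{\sqrt L}.
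\]
The derivative of $\mathrm{err}$ in $\lambda$ obeys the same bound divided by $|\lambda|$. By \eqref{eq:cube} and \eqref{eq:IW}, the main term contributes
\[
-\varsigma^3L^{-3/2}\Big(3W(\nu)+2\sum_{P\sqcup H}(\re\lambda_j)^3\Big)+O(e^{-cL})\le(C-cR^5)L^{-3/2}
\]
to $\re\br{\tilde\varphi}$. By \eqref{eq:M} and \eqref{eq:sc}, the error contributes at most
\[
(Cr+o(1))L\delta^5+CL\big(|s_c|\delta^4+|s_c|^2\delta^3\big)=(Cr+o(1))R^5L^{-3/2}+o(F).
\]
For small $r$, the first term on the right is absorbed by the main term.

Take $\varphi=f$. By Lemma \ref{lem:test}, each of the $F$ remaining excitations contributes at most $-cr^3+o(1)$. So $\re\br f\le CL^{-3/2}-cr^3F$, and \eqref{eq:fg} forces $F=0$. Now take $\varphi=3\varsigma^2g$. Then $3\varsigma^2\re\br g\le(C-cR^5)L^{-3/2}$, and \eqref{eq:fg} forces $R\le C$. The claims follow from \eqref{eq:cube} and \eqref{eq:sc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectrum}}
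\begin{proof}[Proof of (1)]
Extend $(k,E)$ to a joint eigenvalue. This gives a slow mode, to which Proposition \ref{prop:count} applies. Note that $h_--h_+=s/\varsigma^2+O(s^2)$.

Suppose $\tau\to-\infty$. Then there are no excitations, because $|\lambda_j|^2\geq2|\tau|$. So
\[
\br{h_--h_+}=\frac{(1+o(1))e^\nu}{\varsigma\sqrt{2\pi L}}+O(e^{-cL}).
\]
This tends to $0$ but is not exponentially small, since $\tau=o(L)$. That contradicts \eqref{eq:known}.

So along a subsequence $\nu$ converges and $P,H$ are constant, with $|P|=|H|$. Write $k_0$ and $\mathsf e$ for the quantities \eqref{eq:ke} at the limit. Expanding with \eqref{eq:morse} gives
\begin{equation}\label{eq:expand}
\br{h_--h_+}=\frac{I(\nu)-\sum\lambda_j+o(1)}{\varsigma\sqrt L},\qquad
\br\Psi=\frac{2\pi ik_0+o(1)}L,\qquad
\br g=\frac{\varsigma\mathsf e+o(1)}{L^{3/2}}.
\end{equation}
Since $\br{h_\pm}\to0$, the congruence in \eqref{eq:known} is an equality. The first formula in \eqref{eq:expand} now gives \eqref{eq:limit}, and the second gives $k=k_0$. Finally,
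\[
\frac E{1-q}=\br g+(1-\rho)^2\br{h_-}-\rho^2\br{h_+}=\frac{2\pi ik(2\rho-1)}L+\frac{\varsigma\mathsf e+o(1)}{L^{3/2}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (2)]
Let $(P,H,\nu)$ solve \eqref{eq:limit}, with invariants $(k,\mathsf e)$. We first treat $q=0$, where \eqref{eq:W} reads $a_0b_0=\zeta+z\psi$.

For $\nu'$ near $\nu$ let $Y=e^{\nu'+L\Psi}$, a constant multiple of $\psi$. Then \eqref{eq:morse} holds with $s_c=0$. Since $\re\nu>3$, the local zeros of $1+Y$ are simple and analytic in $\nu'$. If $|\im\nu|=\pi$, we indent the contour and continue the labels analytically. As $1+Y$ has winding number zero along the contour, exactly $N$ of its $L$ zeros lie on the right. From these remove the zeros labelled by $H$, and add the zeros on the left labelled by $P$. Let $a_0$ have these $N$ zeros, and let $b_0$ have the others. Then $a_0b_0=\zeta(1+Y)$ for a constant $\zeta=\zeta_L(\nu')$, so we have a solution of \eqref{eq:W}.

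Apply \eqref{eq:WH} to the factorization $1+Y=a_0\cdot(b_0/\zeta)$, with $e^{2\pi ik/L}$ replaced by $a(1)$. This gives $\zeta_L=\exp(-\br{h_--h_+})$. By \eqref{eq:expand}, $\varsigma\sqrt L\log\zeta_L(\nu')$ converges uniformly to $\sum\lambda_j-I(\nu')$, a nonconstant analytic function which vanishes at $\nu$. By Hurwitz's theorem there are $\nu_L\to\nu$ with $\zeta_L(\nu_L)=1$. By the open mapping theorem, this solution is a limit of solutions with $|\zeta|<1$. So it gives an eigenvalue by Proposition \ref{prop:bethe}, and $(k,\widehat E)\to(k,\mathsf e)$ by \eqref{eq:expand}.

For general $q\le q_0<1$, we deform from $0$. By Proposition \ref{prop:top}, there are arbitrarily small circles around $\mathsf e$ which avoid $0$ and the points of $\Sigma$ of momentum $k$. By part (1), applied to arbitrary sequences $q_L\in[0,q_0]$, for large $L$ no $\widehat E$ of momentum $k$ lies on such a circle for any $q\in[0,q_0]$. Eigenvalues are continuous in $q$, so the number inside the circle does not depend on $q$. It is positive at $q=0$.
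\end{proof}

\section{The six vertex model}\label{sec:6v}
In this section we prove Theorem \ref{thm:gap}. For $T=T_y$ we must first show that an eigenvalue close to the unit circle is a slow mode. This follows from a discrete reverse Poincar\'e inequality, modelled on the one for diffusions \cite{BGL14}. Note that $T$ preserves $\pi$, because it commutes with $\cL$.

\begin{lemma}\label{lem:reverse}
For fixed $q\in[0,1)$ and $y>1$, we have $\cE(Tf)\le C(\|f\|_2^2-\|Tf\|_2^2)$ for all $f$.
\end{lemma}

\begin{proof}
Let $\mathbb P_\eta$ be the law of the carriers in one row with input $\eta$. The carriers determine the output $\eta'$. Suppose $\eta_x\neq\eta_{x+1}$, and define a law $\mu_{\eta,x}$ as follows. Start with an empty carrier entering site $x+2$, and sample vertices around the ring up to site $x-1$. Put the content of the carrier at site $x$, and put a particle at site $x+1$. The law of the output is the same for $\eta$ and $\sigma_x\eta$.

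The two vertices at $x$ and $x+1$ are then determined, and their total weight is one of $\beta$, $1-q\beta$, $(1-\beta)(1-q\beta)$, $\beta(1-q\beta)$. All of these are positive. So $\mu_{\eta,x}$ has a bounded density $d_x$ with respect to $\mathbb P_\eta$, which depends only on the three carriers adjacent to these vertices.

A product of $n$ of the stochastic matrices \eqref{eq:carrier} is within $O(\beta^n)$ of a stochastic matrix of rank one. Hence $|\operatorname{Cov}_\eta(d_x,d_{x'})|\le C\beta^{\operatorname{dist}(x,x')}$. The covariance matrix of the $d_x$ therefore has bounded norm, and Bessel's inequality gives
\[
\sum_{x:\,\eta_x\ne\eta_{x+1}}|\mu_{\eta,x}(f)-Tf(\eta)|^2=\sum_{x:\,\eta_x\ne\eta_{x+1}}|\operatorname{Cov}_\eta(f(\eta'),d_x)|^2\le C\operatorname{Var}_\eta f(\eta').
\]
Compare both $Tf(\eta)$ and $Tf(\sigma_x\eta)$ with $\mu_{\eta,x}(f)$, and average over $\eta$. The average of the variance is $\|f\|_2^2-\|Tf\|_2^2$.
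\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The statement for $\cL$ follows from Theorem \ref{thm:spectrum} and Proposition \ref{prop:top}.

Let $\Lambda=\A(y)/(1+q^{L-N}\beta^L)$ come from a joint eigenvalue with $E\neq0$, and suppose $|\Lambda|\geq1-KL^{-3/2}$. Applying Lemma \ref{lem:reverse} to a joint eigenvector and using (F1) gives $\re E\geq-CKL^{-3/2}$. So it suffices to compute $|\Lambda|$ for slow modes.

Let $s_0<-(1-\rho)$ be the point corresponding to $y$. There are real $\gamma_\pm,\gamma$ such that
\[
\log(1-s/s_0)=\gamma_-h_-+\gamma_+h_++\gamma g+O(s^4).
\]
To find $\gamma$, differentiate and multiply by $(1-\rho+s)(\rho-s)$. This turns $h_\pm'$ into linear polynomials and $g'$ into $-s^2$. Comparing coefficients of $s^2$,
\[
\gamma=\frac{(1-\rho+s_0)(\rho-s_0)}{s_0^3}=\frac{y(y-1)}{(\rho+(1-\rho)y)^3}>0.
\]
By Proposition \ref{prop:count}, the remainder contributes $O(L^{-2})$ to $\br{\log(1-\cdot/s_0)}$. Now \eqref{eq:WH} and \eqref{eq:known} give
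\[
\log|\Lambda|=\gamma\varsigma L^{-3/2}\big(\re\widehat E+o(1)\big).
\]
The result follows from Theorem \ref{thm:spectrum} and Proposition \ref{prop:top}.
\end{proof}

\end{document}
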